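\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}

\title{Entropy boundary layers and global supersonic flow past a cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathbf{A}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\Mb}{\mathbf{M}}
\newcommand{\Nb}{\mathbf{N}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Fb}{\mathbf{F}}
\newcommand{\Lb}{\mathbf{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}_L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We study steady axisymmetric supersonic flow past a perturbed infinite cone for the full Euler system.
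We construct global solutions with a single shock, smooth behind it.
The ground state is a Taylor--Maccoll flow subject to one explicit inequality.
This inequality holds for every cone angle and every shock strength if $1<\gamma\leqslant5$ and the Mach number on the cone is at least $\sqrt{3/2}$.
The pressure and the direction of the flow converge to the ground state at an algebraic rate.
The entropy forms a boundary layer, whose amplitude may be large.
For potential flow, the same proof applies to every supersonic conical flow.
\end{abstract}

\maketitle

\section{Introduction}

We consider the \textbf{steady Euler system} for an axisymmetric flow without swirl of a polytropic gas with exponent $\gamma>1$.
Let $R$ be the distance to the axis, $u$ the velocity in a meridian half-plane, $p$ the pressure and $\rho$ the density.
The entropy $s$ is normalized by $p=(e^s\rho)^\gamma$. We set
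\[
h:=\frac{\gamma}{\gamma-1}\frac p\rho,\qquad c^2:=(\gamma-1)h,\qquad q:=|u|,\qquad M:=q/c .
\]
A uniform supersonic stream $(q_\infty,p_\infty,\rho_\infty)$, parallel to the axis, meets a body of revolution.
Between the body and an unknown shock, the flow satisfies
\begin{equation}\label{euler}
\dv(R\rho u)=0,\qquad \rho\,u\cdot\nabla u+\nabla p=0,\qquad u\cdot\nabla s=0,\qquad h+\tfrac12q^2=B,
\end{equation}
where $B$ is the Bernoulli constant of the stream.
The velocity is tangent to the body. The Rankine--Hugoniot relations and the entropy condition hold on the shock.
When the body is a straight cone which is not too wide, this problem has the conical solutions of G.I.~Taylor and J.W.~Maccoll \cite{TM}, \cite{CF}.

A classical question is whether a supersonic conical flow persists \textbf{up to infinity} when the cone is slightly deformed, or whether new shocks appear.
For the \textbf{potential equation}, S.~Chen, Z.~Xin and H.~Yin \cite{CXY} obtained a global solution with one shock, which converges to the conical flow like the power $-1/4$ of the distance.
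This was extended by D.~Cui and H.~Yin \cite{CY1}, \cite{CY2}, by D.~Hu and Y.~Zhang \cite{HZ}, and to three-dimensional perturbations by J.~Li, I.~Witt and H.~Yin \cite{LWY}.
Solutions of bounded variation are studied in \cite{CKZ}, \cite{CPZ}.
These works require the incoming speed to be sufficiently large.

Less is known for the \textbf{full Euler system}.
S.~Chen \cite{Chen} solved the problem near the vertex.
W.-C.~Lien and T.-P.~Liu \cite{LL} built global weak solutions by a Glimm scheme, for slender cones and weak shocks.
They noticed that the vorticity and the variations of entropy gather in a thin layer.
G.~Xu and H.~Yin \cite{XY} showed that, because of the rotation, there is no global solution with one shock which is stable in the sense known for potential flow.
To our knowledge, it has remained open whether the flow behind the shock stays smooth, and no global result covers strong shocks.

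We answer this question, outside a narrow transonic range, by treating the obstruction as an \textbf{entropy boundary layer}.
The idea comes from F.~Sueur \cite{S}, who localized at the wall a condition of C.~Cheverry, O.~Gu\`es and G.~M\'etivier \cite{CGM}.
For the unsteady Euler system on a finite time interval, he proved the stability of large entropy layers when the particle derivatives of the ground velocity and pressure vanish on the wall.
The layer then acts on the other unknowns through a factor which vanishes on the wall, and conormal estimates of the entropy suffice.
That condition is exceptional for unsteady flows.
Every conical flow satisfies it, since on the cone the gas moves along straight lines at constant speed and pressure.

\section{Overview of the results}

We fix a Taylor--Maccoll flow $(u^0,p^0,s^0)$, called the \textbf{ground state}, with cone angle $\theta_c$ and shock angle $\theta_s<\pi/2$.
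It depends only on the polar angle $\theta$, and we continue it slightly beyond $[\theta_c,\theta_s]$.
Subscripts $c$ and $s$ denote its values on the cone and just behind the shock.
We assume throughout that $M_c>1$.
With $r$ the distance to the vertex, we use the Cartesian coordinates
\[
X:=r\cos(\theta-\theta_c),\qquad Y:=r\sin(\theta-\theta_c),
\]
and we write $u=(u_1,u_2)$ and $\beta:=u_2/u_1$.
The wall is $Y=b(X)$.
The point of the shock with abscissa $X$ has polar angle $\theta_s+\xi(X)$, and the tangent at this point makes the angle $\theta_s+\delta(X)$ with the axis.
The stream function $\psi$ vanishes on the wall and satisfies $\nabla\psi=R\rho\,(-u_2,u_1)$.

The entropy is a function of $\psi$, and $\psi$ is comparable to $X(Y-b)$.
Any variation of entropy is therefore pressed against the wall, in a layer of thickness $O(1/X)$.
The curved shock also keeps producing entropy, which acts back on the shock through the pressure.
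We measure this feedback by
\begin{equation}\label{Q}
Q:=\frac{\Lambda\,n^2\big(\frac{\gamma-1}2+M_c^{-2}\big)^2}
{3\big(1+\frac{\gamma+1}2n\big)\big(1-n(\gamma-1+M_c^{-2})\big)},
\end{equation}
where
\[
n:=\frac1\gamma\Big(1-\frac{p_\infty}{p_s}\Big),\qquad
\Lambda:=\max\Big(1,\frac1{2(M_c^2-1)}\Big).
\]
Since $Q$ increases with $n$ and $0<n<1/\gamma$, we have, \textbf{for every shock strength},
\begin{equation}\label{Qb}
Q\leqslant\frac{2\Lambda\big(\frac{\gamma-1}2+M_c^{-2}\big)^2}{3(3\gamma+1)(1-M_c^{-2})},
\qquad\text{and}\qquad Q\leqslant\frac{3\gamma+1}{18}\quad\text{if } M_c^2\geqslant\frac32 .
\end{equation}

We prescribe the flow on the section $X=1$.
Fix $K_0\geqslant1$, $\kappa_1>0$ and a compact interval $I\ni0$ such that
\[
e^{\max I}<\frac{2+(\gamma-1)M_c^2}{\gamma+1}.
\]
This says that the states with pressure $p_c$ and entropy in $s^0+I$ are supersonic.
Put $\tilde V:=(p-p^0(\theta),\beta-\beta^0(\theta))$.
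We say that the \textbf{data have size $\eps$} if they are smooth, compatible at all orders on the wall and on the shock, and satisfy:
\begin{enumerate}[(D1)]
\item $|X^{i-1}b^{(i)}(X)|\leqslant K_0\eps X^{-\kappa_1}$ for $X\geqslant1$ and $0\leqslant i\leqslant4$;
\item at $X=1$, $|\xi|+|\delta|+\|\tilde V\|_{C^1}\leqslant K_0\eps$ and $\|\partial_Y^2\tilde V\|_{L^2}\leqslant K_0\sqrt\eps$;
\item at $X=1$, $s-s^0=\sigma_L+\sigma_S$, where $\|\sigma_S\|_{C^2}\leqslant K_0\eps$, while $\sigma_L$ takes values in $I$, vanishes for $Y\geqslant b(1)+\eps$, and satisfies $|\partial_Y^j\sigma_L|\leqslant K_0\eps^{-j}$ for $j\leqslant2$.
\end{enumerate}
The layer $\sigma_L$ is thin, but it is not small.

\begin{theo}\label{main}
Assume that $Q<1$. Let $0<\kappa<\min(1,\kappa_1)$ satisfy
\begin{equation}\label{H}
Q<(1-\kappa)(1-\kappa/3).
\end{equation}
There exist $\eps_0,C>0$ such that, for data of size $\eps\leqslant\eps_0$, the free boundary problem has a unique solution on $\{X\geqslant1\}$ which is smooth between the wall and the shock. It has the following properties.
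\begin{enumerate}[$(i)$]
\item Uniformly up to the wall and the shock,
\[
|\tilde V|+X|\nabla\tilde V|+|\xi|+|\delta|+X|\delta'|\leqslant C\sqrt\eps\,X^{-\kappa}.
\]
\item The entropy is $s=s^0+S_L(\psi)+S(\psi)$, where $S_L$ is $\sigma_L$ written as a function of $\psi$, and
\[
|S(\psi)|+\psi|S'(\psi)|\leqslant C\sqrt\eps\,(1+\psi)^{-\kappa/2}.
\]
\item The layer has a limiting profile. Along the streamline $\psi$, as $X\to\infty$,
\[
X(Y-b(X))\longrightarrow\frac1{\sin\theta_c}\int_0^\psi\frac{d\psi'}{(\rho q)(p_c,s(\psi'))}.
\]
\end{enumerate}
\end{theo}

By \eqref{Qb}, the theorem applies whenever $\gamma\leqslant5$ and $M_c^2\geqslant3/2$.
For air ($\gamma=7/5$) it applies whenever $M_c\geqslant1.15$. One may take $\kappa=0.6$ if $M_c^2\geqslant3/2$, and $\kappa=0.9$ if $M_c\geqslant2$, provided that $\kappa_1$ is larger.
For comparison, the rate is exactly $X^{-1}$ when the cone is merely translated along its axis.

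\begin{coro}\label{cor}
Assume that $Q<1$. Consider a body which satisfies \textup{(D1)} and which coincides, for $X\leqslant2$, with the cone of a Taylor--Maccoll flow whose shock angle is within $\eps$ of $\theta_s$.
If $\eps$ is small, there is a global flow past this body, with one shock attached to the vertex and no other singularity. It satisfies $(i)$--$(iii)$ with $S_L=0$.
\end{coro}

Indeed, conical flows depend smoothly on the shock angle, so the flow near the vertex provides data of size $\eps$.
There is no conflict with \cite{XY}.
In general $s-s^0$ does not tend to $0$ uniformly, and the vorticity $R\rho h\,ds/d\psi$ grows linearly along every streamline on which $ds/d\psi\neq0$.

For potential flow there is no feedback, and the restriction on the Mach number disappears.

\begin{theo}\label{pot}
Consider the potential equation, and a conical flow with an admissible shock and $M_c>1$.
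Let $0<\kappa<\min(1,\kappa_1)$.
For smooth compatible data satisfying \textup{(D1)} and \textup{(D2)} with $\eps$ small, there is a unique global smooth solution, and it satisfies $(i)$.
\end{theo}

\textit{In section \ref{ground}}, we collect the monotonicity properties of the ground state.

\textit{In section \ref{red}}, we \textbf{reduce} the problem to a $2\times2$ symmetric system on a strip.
We use the stream function as a coordinate, so that the entropy solves an exactly linear transport equation.
We subtract the ground state at the same physical point, in the spirit of the good unknown of S.~Alinhac \cite{Al}.
The condition of \cite{S} appears there as a \textbf{transparency} property.

\textit{In section \ref{lin}}, we study the \textbf{linearized problem}.
Weighted multipliers were already the main tool of \cite{CXY}.
Here we use the generator of dilations, with a weight chosen so that the energy identity is exact.
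The shock is dissipative for every supersonic ground state, and \eqref{H} ensures that this dissipation exceeds the feedback of the entropy.

\textit{In section \ref{stab}}, we prove \textbf{conormal estimates} which are uniform in $\eps$ and in $X$.
In the layer, the coefficients and their conormal derivatives are perturbed by quantities of order one.
We absorb them with a multiplier of Morawetz type \cite{Mo}, which expresses that sound waves cross the layer quickly.

\section{Cases left open}

We do not treat the near-sonic ground states for which $Q\geqslant1$. We have no reason to think that they are unstable.
Perturbations which are not axisymmetric are not considered.
Finally, large layers are expected downstream of a blunted tip. Theorem \ref{main} describes their propagation, but we do not construct the flow around such a tip.

\section{Setting of the notations}

We write $a^\perp:=(-a_2,a_1)$, $a\wedge a':=a^\perp\cdot a'$ and $D:=\partial_X+\beta\partial_Y$.
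By the Bernoulli law, $\rho$ and $u$ are smooth functions of $(p,\beta,s)$. Since $dh=dp/\rho+h\,ds$, we have Crocco's identity
\begin{equation}\label{crocco}
u\cdot\nabla u+\rho^{-1}\nabla p=(\curl u)\,u^\perp-h\nabla s .
\end{equation}
For $u_1>0$, the system \eqref{euler} is equivalent to $Ds=0$ together with
\begin{equation}\label{sym}
\Mb\,D\begin{bmatrix}p\\ \beta\end{bmatrix}+\J\,\partial_Y\begin{bmatrix}p\\ \beta\end{bmatrix}
+\frac1R\begin{bmatrix}\sin\theta_c+\beta\cos\theta_c\\0\end{bmatrix}=0,
\end{equation}
where
\[
\Mb:=\frac1{q^2}\begin{bmatrix}(M^2-1)/\rho&-u_1u_2\\-u_1u_2&\rho u_1^4\end{bmatrix},
\qquad \J:=\begin{bmatrix}0&1\\1&0\end{bmatrix}.
\]
Indeed, up to multiples of $Ds$, the first line is $\dv(R\rho u)/(R\rho u_1)$ and the second line is $\rho u_1Du_2+\partial_Yp$.
We have $\det\Mb=u_1^2q^{-2}(u_1^2/c^2-1)$, so $\Mb$ is positive definite when $u_1>c$.

The constants $C$ and $c_0>0$ may change from line to line. They depend only on the ground state, $K_0$, $I$, $\kappa$ and $\kappa_1$.
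We denote by $\|\cdot\|$ the norm of $L^2(0,1)$.

\section{Conical ground states}\label{ground}

In this section and in section \ref{lin}, the letters $\rho$, $h$, $c$, $q$, $M$, $u$ refer to the ground state, and a prime on them means $d/d\theta$.
Write $u=w\,e_r+v\,e_\theta$. The flow is irrotational and solves
\begin{equation}\label{TMode}
w'=v,\qquad v'=-w-A,\qquad\text{where}\quad N:=1-\frac{v^2}{c^2},\quad A:=\frac{w+v\cot\theta}N .
\end{equation}
Thus $u'=-Ae_\theta$ and $h'=vA$. We have $v<0$ on $]\theta_c,\theta_s]$ and $v_c=0$. In particular
\begin{equation}\label{cond}
u\cdot\nabla u=0\quad\text{and}\quad u\cdot\nabla p^0=0\qquad\text{on the cone},
\end{equation}
which is the condition of \cite{S}.

Let $k:=\rho_\infty/\rho_s\in\,]0,1[$ and $v_-:=q_\infty\sin\theta_s$. The Rankine--Hugoniot relations \cite{CF} give
\begin{equation}\label{RH}
w_s=q_\infty\cos\theta_s,\qquad |v_s|=kv_-,\qquad (1-k)v_-|v_s|=nc_s^2,\qquad N_s=\frac{\gamma+1}2n .
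\end{equation}
Hence $(NA)_s=(1-k)w_s$. Let $f$ be a primitive of $vw/(Nc^2)$.

\begin{lem}\label{mono}
On $[\theta_c,\theta_s]$ we have $0<NA\leqslant w$ and $u_1>c$.
The functions $|v|$, $q$, $M$, $e^{-f}$ and $\rho e^{-f}$ are nondecreasing, and $w$ and $N$ are nonincreasing.
\end{lem}

\begin{proof}
The function $u_R:=w\sin\theta+v\cos\theta=NA\sin\theta$ is positive at $\theta_s$ and solves $u_R'=-u_R\cot\theta/N$.
Follow the solution from $\theta_s$ towards $\theta_c$. As long as $N>0$, we get $A>0$, $w\geqslant w_s>0$, $|v|'=w+A>0$ and $h'\leqslant0$.
Therefore $N\geqslant N_s>0$, and these inequalities hold down to $\theta_c$.
They give the statements on $|v|$, $q$, $M$, $w$ and $N$.

Since $v\leqslant0$, we have $NA\leqslant w$, $f'\leqslant0$ and $(\log\rho)'=vA/c^2\geqslant f'$.
Finally $u_1'=A\sin(\theta-\theta_c)\geqslant0$ and $c'\leqslant0$, while $u_1=q>c$ on the cone.
\end{proof}

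\section{Reduction of the system}\label{red}

Consider a smooth solution. Let $\Psi(X)$ be the value of $\psi$ on the shock, and $R_*(X)$ the value of $R$ there.
Conservation of mass across the shock gives
\[
\Psi=\tfrac12\rho_\infty q_\infty R_*^2+\mathfrak m
\]
with a constant $\mathfrak m$. It vanishes for the ground state. By (D1)--(D3), the mass flux through $X=1$ is perturbed by $O(\eps)$, so $|\mathfrak m|\leqslant C\eps$.
We take as independent variables
\[
t:=\frac12\log\frac{\Psi(X)}{\Psi(1)},\qquad y:=\frac\psi{\Psi(X)}\in[0,1].
\]
Then
\begin{equation}\label{chain}
XD=\mathfrak n\,(\partial_t-2y\partial_y),\qquad X\partial_Y=\mathfrak j\,\partial_y,
\qquad\text{with}\quad \mathfrak n:=\frac{X\Psi'}{2\Psi},\quad \mathfrak j:=\frac{XR\rho u_1}\Psi .
\end{equation}
For the ground state, $t=\log X$ and $\theta=\theta^0(y)$, where $\theta^0$ is a smooth diffeomorphism of $[0,1]$ onto $[\theta_c,\theta_s]$.

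We gather the data in
\[
\dd:=(\mathfrak mX^{-2},\ b/X,\ b',\ Xb'').
\]
On the wall, $\beta-\beta^0$ equals $\mathfrak b:=b'-\beta^0(\theta_c+\arctan(b/X))$. Our unknowns are
\[
V=(V_p,V_\beta):=\tilde V-(0,(1-y)\mathfrak b),\qquad \sigma:=s-s^0,\qquad \eta:=\theta-\theta^0(y).
\]
We write $G:=(V,\eta,\xi,\delta,\dd)$. This vector will be uniformly small, whereas $\sigma$ will not.

\begin{prop}\label{reduction}
The solution satisfies
\begin{gather}
\Lb V:=\A\,(\partial_t-2y\partial_y)V+\J\partial_yV=\Hc,\qquad V_\beta|_{y=0}=0,\label{eV}\\
(\partial_t-2y\partial_y)\sigma=0,\label{es}\\
\partial_y\eta=\mathcal K,\qquad \eta|_{y=0}=\arctan(b/X),\label{ee}\\
(V,\sigma)|_{y=1}=\mathcal R(\delta,\xi),\qquad \partial_t\xi=(\delta-\xi)\,\mathcal T(\delta,\xi,\dd).\label{esh}
\end{gather}
Here $\mathcal R$ and $\mathcal T$ are smooth near $0$, with $\mathcal R(0)=0$ and $\mathcal T(0)=1$.
The coefficients $\A$, $\Hc$, $\mathcal K$ are smooth functions of $(y,\sigma,G)$ near the compact set
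\[
\{(y,0,0):0\leqslant y\leqslant1\}\cup\{(0,\sigma,0):\sigma\in I\}.
\]
The matrix $\A$ is symmetric and positive definite. The function $\mathcal K$ does not depend on $\delta$, and $\mathcal K(y,0,0)=0$. Finally
\begin{gather}
\Hc(y,0,G)=0\quad\text{whenever }V=0\text{ and }\dd=0,\label{H1}\\
\Hc(0,\sigma,0)=0 .\label{H2}
\end{gather}
\end{prop}

\begin{proof}
The quantity $\Psi/X^2$ is a smooth function of $(\xi,\dd)$, and $\mathfrak n$ is a smooth function of $(\xi,\delta,\dd)$ which equals $1$ at $0$.
Equation \eqref{es} is $Ds=0$. Equation \eqref{ee} follows from $\partial_y\theta=\cos^2(\theta-\theta_c)/\mathfrak j$.
The state behind the shock is a smooth function of $\delta$, and the ground state is evaluated there at $\theta_s+\xi$. Moreover
\[
X\frac d{dX}\tan(\theta_s+\xi-\theta_c)=\tan(\theta_s+\delta-\theta_c)-\tan(\theta_s+\xi-\theta_c).
\]
This gives \eqref{esh}.

Let $V^0:=(p^0,\beta^0)$ and $D^0:=\partial_X+\beta^0\partial_Y$. Subtracting from \eqref{sym} the same equation for the ground state, we get
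\[
\Mb D\tilde V+\J\partial_Y\tilde V
=-(\Mb-\Mb^0)D^0V^0-(\beta-\beta^0)\Big(\Mb\,\partial_YV^0+\frac1R\begin{bmatrix}\cos\theta_c\\0\end{bmatrix}\Big).
\]
Multiply by $X/\mathfrak j$ and move the terms in $\mathfrak b$ to the right.
Both $\mathfrak b$ and $\partial_t\mathfrak b$ are smooth functions of $(\dd,\xi,\delta)$ which vanish with $\dd$.
We obtain \eqref{eV} with $\A=\mathfrak n\Mb/\mathfrak j$, which is positive by Lemma \ref{mono} and the choice of $I$.

When $V=0$ and $\dd=0$, only the term $(\Mb-\Mb^0)D^0V^0$ remains on the right.
It vanishes if $\sigma=0$. By \eqref{cond}, it also vanishes if $\theta=\theta_c$.
\end{proof}

\section{The linearized problem}\label{lin}

A superscript $0$ on $\A$, $\Lb$ or on a derivative of $\Hc$ denotes its value at $(\sigma,G)=0$.
By \eqref{H1}, for $\dd=0$ the linearization of \eqref{eV} is $\Lb^0V=\Hc^0_VV+\Hc^0_\sigma\sigma$.

\begin{prop}\label{mult}
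Assume \eqref{H}. There are smooth functions $a_0,a_1$ on $[0,1]$, with $a_0(0)>0$ and $a_1(0)=0$, for which the following holds. Set
\[
\Nb^0:=a_0\,\mathrm{Id}+a_1\J\A^0,\qquad \Pb^0:=\A^0\Nb^0,\qquad \Fb^0:=(\J-2y\A^0)\Nb^0 .
\]
For all functions $V$ and $\sigma$,
\begin{multline}\label{id}
e^{2\kappa t}\,\Nb^0V\cdot(\Lb^0V-\Hc^0_VV-\Hc^0_\sigma\sigma)\\
=\tfrac12\partial_t(e^{2\kappa t}V\cdot\Pb^0V)+\tfrac12\partial_y(e^{2\kappa t}V\cdot\Fb^0V)+e^{2\kappa t}\mathcal B^0(y;V,\sigma),
\end{multline}
where $\mathcal B^0$ is a quadratic form in $(V,\sigma)$. Moreover:
\begin{enumerate}[$(a)$]
\item $\Pb^0$ is positive definite and $\Fb^0$ is invertible;
\item if $(V,\sigma)=d\mathcal R(0)(\delta,\xi)$, then $\sigma=\alpha_3\delta$ and $\frac12V\cdot\Fb^0(1)V=c_1\delta^2+c_2\delta\xi$, with constants $\alpha_3$, $c_1>0$ and $c_2>0$;
\item $\mathcal B^0\geqslant c_0|V|^2-\mu(y)\sigma^2$, where $\mu\geqslant0$ is bounded and
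\[
\alpha_3^2\int_0^1\mu(y)\,y^{-\kappa}\,dy<c_1 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
The proof has five steps.

\smallskip\noindent\textbf{Step 1} (A div--curl system).
Let $\dot u$ be the linearized velocity. Put
\[
\lambda:=h/q^2,\qquad U:=\dot u+\lambda\sigma u,\qquad \mathbf G:=\mathrm{Id}-u\otimes u/c^2 .
\]
The Bernoulli law gives $u\cdot U=-V_p/\rho$, and $u\wedge U=u_1^2V_\beta$.
So $U$ is an invertible linear function of $V$ alone.

The density is proportional to $h^{1/(\gamma-1)}e^{-\gamma s/(\gamma-1)}$, so the linearization of $\rho u$ is
\begin{equation}\label{flux}
\rho\Big(\mathbf G\dot u-\frac\gamma{\gamma-1}\sigma u\Big)=\rho\big(\mathbf GU-(1+\lambda)\sigma u\big).
\end{equation}
Here we used $\lambda M^2=1/(\gamma-1)$.
By \eqref{flux} and \eqref{crocco}, up to multiples of $u\cdot\nabla\sigma$, the linearized equations of mass and momentum are
\begin{equation}\label{dc}
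\dv(R\rho\,\mathbf GU)=R\rho\,\sigma\,u\cdot\nabla\lambda,\qquad \curl U=\sigma\,\nabla\lambda\wedge u .
\end{equation}
Neither \eqref{dc} nor the linearization of \eqref{eV} contains a derivative of $\sigma$.
Hence these two systems differ only by the change of unknown $V\mapsto U$ and by nonzero factors in front of each line.

\smallskip\noindent\textbf{Step 2} (The energy identity).
Let $m:=(\mathbf GU)_\theta$. Then
\begin{equation}\label{alg}
U_\theta=\frac mN+f'U_r,\qquad (\mathbf GU)_r=-\frac{M^2-1}NU_r-f'm,\qquad
U\cdot\mathbf GU=\frac{m^2-(M^2-1)U_r^2}N .
\end{equation}
Put $g:=-\log\cos(\theta-\theta_c)$, so that $\log r=t+g$.
In the variables $(t,\theta)$, with $\Delta:=\partial_\theta-(f'+g')\partial_t$, the system \eqref{dc} reads
\begin{align*}
\frac{M^2-1}N(\partial_t+2)U_r-\frac{\Delta(\rho\sin\theta\,m)}{\rho\sin\theta}+2f'm+\sigma\lambda'v&=0,\\
\frac1N(\partial_t+1)m-\Delta U_r+f'U_r+\sigma\lambda'w&=0 .
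\end{align*}
Introduce the weight
\[
W:=\rho\sin\theta\;e^{-3f}e^{2\kappa(f+g)} .
\]
Multiply the two left-hand sides by $e^{2\kappa t}WU_r$ and $e^{2\kappa t}Wm$, and add.
The factor $e^{-3f}$ absorbs the term $3f'mU_r$, and $\Delta e^{2\kappa(t+f+g)}=0$. The sum is therefore
\begin{equation}\label{id2}
\partial_t(e^{2\kappa t}W\mathsf e)-\partial_\theta(e^{2\kappa t}WmU_r)
+e^{2\kappa t}W\big(\mathsf d+\sigma\lambda'(vU_r+wm)\big),
\end{equation}
where
\[
\mathsf e:=\frac{m^2+(M^2-1)U_r^2}{2N}+(f'+g')mU_r,\qquad
\mathsf d:=\frac{(1-\kappa)m^2+(2-\kappa)(M^2-1)U_r^2}N .
\]
The form $\mathsf d$ is positive definite.
The vector $e_r-g'e_\theta$ is parallel to the $X$ axis, and $u_1>c$. The last formula of \eqref{alg}, applied to this vector, gives $N^2(f'+g')^2<M^2-1$.
So $\mathsf e$ is positive definite too.

Dividing \eqref{id2} by $dy/d\theta$, we obtain \eqref{id} with some smooth matrix $\Nb^0(y)$.
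The matrices $\Pb^0$ and $\Fb^0$ are symmetric, and $\frac12V\cdot\Fb^0V=-WmU_r$. This proves $(a)$.

\smallskip\noindent\textbf{Step 3} (Form of the multiplier).
The matrices $\A^0\Nb^0$ and $\J\Nb^0$ are symmetric, so $\Nb^0$ commutes with $\J\A^0$.
The latter has a negative determinant, hence two distinct real eigenvalues.
Thus $\Nb^0=a_0\,\mathrm{Id}+a_1\J\A^0$ with smooth $a_0$, $a_1$.

At $y=0$ we have $m=wV_\beta$, so the form $V\cdot\Fb^0V=2a_0V_pV_\beta+a_1V\cdot\A^0V$ vanishes when $V_\beta=0$.
Hence $a_1(0)=0$. Then $a_0(0)>0$, because $\Pb^0$ is positive.

\smallskip\noindent\textbf{Step 4} (The shock).
In this step all quantities are taken at $\theta_s$.
Let $v_+:=kv_-$. The jump relations are
\[
p=p_\infty+\rho_\infty v_-(v_--v_+),\qquad h=h_\infty+\tfrac12(v_-^2-v_+^2).
\]
Differentiating them, we find $h\,ds=dh-dp/\rho=(1-k)^2v_-\,dv_-$.
A rotation of the shock by $\delta$ changes $v_-$ by $w\delta$. So
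\[
\sigma=\alpha_3\delta,\qquad \alpha_3:=(1-k)^2v_-w/h .
\]
To first order, the tangent to the shock is $e_r+\delta e_\theta$ and its normal is $e_\theta-\delta e_r$.
Continuity of the tangential velocity changes the component of $u$ along $e_r$ by $-(1-k)v_-\delta$.
Continuity of the mass flux changes the component of $\rho u$ along $e_\theta$ by $\rho(1-k)w\delta$.
Subtracting the ground state at $\theta_s+\xi$ adds $A\xi e_\theta$ to $\dot u$, and $NA=(1-k)w$.
With \eqref{flux} and \eqref{RH}, we get
\begin{equation}\label{bc}
U_r=-\alpha_1\delta,\qquad m=(1-k)w\,(\alpha_2\delta+\xi),
\end{equation}
where
\begin{align*}
\alpha_1&:=(1-k)v_-\Big(1-(1-k)\frac{w^2}{q^2}\Big)\geqslant k(1-k)v_-,\\
\alpha_2&:=1-n(\gamma-1+M_s^{-2})\geqslant1-n(\gamma-1+M_c^{-2})>0 .
\end{align*}
This proves $(b)$, with $c_2:=W_s\alpha_1(1-k)w_s$ and $c_1:=\alpha_2c_2$.

\smallskip\noindent\textbf{Step 5} (The feedback of the entropy).
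Let $0<\tau<1$. Since $2-\kappa\geqslant2(1-\kappa)$ and $M\geqslant M_c$, Young's inequality gives
\[
|\sigma\lambda'(vU_r+wm)|\leqslant\tau\mathsf d+\frac{\Lambda Nq^2\lambda'^2}{4\tau(1-\kappa)}\,\sigma^2 .
\]
We have $\lambda'=2BvA/q^4$. So the first inequality of $(c)$ holds with
\[
\mu\,dy=\frac{\Lambda B^2}{\tau(1-\kappa)}\,\frac{Wv^2NA^2}{q^6}\,d\theta .
\]
We bound the factors one at a time, by Lemma \ref{mono}.
\begin{enumerate}[$\bullet$]
\item For the ground state, $\psi=\frac12r^2\rho|v|\sin\theta$. So $y$ is proportional to $e^{2g}\rho|v|\sin\theta$, and $Wy^{-\kappa}|v|^\kappa$ is proportional to
$(\rho e^{-f}\sin\theta)^{1-\kappa}e^{-(2-\kappa)f}$, which is nondecreasing. Hence
\[
Wy^{-\kappa}\leqslant W_s\,|v_s|^\kappa|v|^{-\kappa}.
\]
\item We have $d|v|=(w+A)\,d\theta$ and $NA\leqslant w$. Hence
\[
NA^2\,d\theta=\frac{(NA)^2}{Nw+NA}\,d|v|\leqslant\frac w{1+N_s}\,d|v| .
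\]
\item Since $w_s\leqslant w\leqslant q$ and $q\geqslant q_c$, we have $w/q^6\leqslant1/(w_sq_c^4)$.
\end{enumerate}
It follows that
\[
\int_0^1\mu\,y^{-\kappa}dy\leqslant\frac{\Lambda B^2W_s|v_s|^3}{\tau(1-\kappa)(3-\kappa)(1+N_s)\,w_sq_c^4}.
\]
On the other hand $c_1\geqslant\alpha_2W_sk(1-k)^2v_-w_s$. By \eqref{RH},
\[
\frac{(1-k)^2v_-|v_s|^3}{k\,h_s^2}=(\gamma-1)^2n^2,\qquad\text{and}\qquad
(\gamma-1)\frac B{q_c^2}=\frac{\gamma-1}2+M_c^{-2}.
\]
Therefore
\[
\frac{\alpha_3^2}{c_1}\int_0^1\mu\,y^{-\kappa}dy\leqslant\frac{Q}{\tau(1-\kappa)(1-\kappa/3)} .
\]
By \eqref{H}, this is less than $1$ when $\tau$ is close to $1$.
\end{proof}

\section{Stability}\label{stab}

We write $Z^{(j)}:=\partial_t^jZ$. By \eqref{es}, these are the conormal derivatives $(2y\partial_y)^j$ when they act on $\sigma$.
We continue $\sigma_L$ along the streamlines, and we put $\sigma_S:=\sigma-\sigma_L$.

At $X=1$, the map $y\mapsto Y$ is bi-Lipschitz uniformly in $\eps$. Its second derivative is $O(1/\eps)$ in the layer and $O(1)$ elsewhere.
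So (D3) and \eqref{es} provide a constant $C_0$ such that $\sigma_L$ is supported in
\[
L:=\{y\leqslant\ell(t)\},\qquad \ell(t):=C_0\eps e^{-2t},
\]
and such that, for $j\leqslant2$,
\begin{equation}\label{layer}
|\sigma_L^{(j)}|+\ell\,|\partial_y\sigma_L|\leqslant C\one,\qquad
|\sigma_S^{(j)}|\leqslant C\eps\quad\text{where } ye^{2t}\leqslant1 .
\end{equation}
By Proposition \ref{mult}$(a)$, the matrix $\J-2y\A^0$ is invertible.
After shrinking the neighborhood in Proposition \ref{reduction}, the matrix $\J-2y\A$ has a bounded inverse there.

\subsection{Local solutions and initial data}

We use the classical local theory of free boundary problems for hyperbolic systems in one space variable \cite{LY}, with $X$ as time, in the following form.

\smallskip
\emph{Let the data be smooth and compatible at all orders. Assume that the wall and the shock are separated, that $u_1>c$, that the shock satisfies the Lax inequalities, and that the derivative in $\delta$ of the state behind the shock has a nonzero component on the acoustic mode which travels towards the shock.
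Then there is a unique smooth solution on a maximal interval $[1,X_*[$.
It can be continued as long as $(p,\beta,s)$ is bounded in $C^1$ and these assumptions hold uniformly.}
\smallskip

Near the wall one takes $\psi$ as space variable; the entropy is then known and the wall is not characteristic for \eqref{sym}.
The last assumption holds near the ground state.
Indeed, the two acoustic modes diagonalize $\Pb^0$ and $\Fb^0$. The form $\Fb^0(1)$ is negative on the mode which leaves the shock, while $c_1>0$.

We define the energy
\[
\mathcal E(t):=e^{2\kappa t}\sum_{j\leqslant2}\big(\|V^{(j)}(t)\|^2+|\xi^{(j)}(t)|^2\big).
\]
The next lemma relies on the transparency property. Without \eqref{H2}, the function $V^{(2)}$ would have size $1/\eps$ in the layer.

\begin{lem}\label{init}
For data of size $\eps$, we have at $t=0$
\[
|G|+|G^{(1)}|+|\partial_yV|\leqslant C\sqrt\eps,\qquad
\mathcal E+\sum_{j\leqslant2}\|\sigma^{(j)}\|^2\leqslant C\eps .
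\]
\end{lem}

\begin{proof}
The bound on $\sigma^{(j)}$ follows from \eqref{layer}.
The function $\rho u_1$ is perturbed by $O(\eps)$ in $L^1$, so $\eta=O(\eps)$. By (D1)--(D3) and \eqref{ee},
\[
|G|+|\partial_yV|\leqslant C\eps,\quad \|\partial_y^2V\|\leqslant C\sqrt\eps,\quad
|\partial_y\eta|\leqslant C(\eps+\one),\quad |\partial_y\sigma|\leqslant C(\eps+\eps^{-1}\one).
\]
Properties \eqref{H1} and \eqref{H2} give
\begin{equation}\label{transp}
|\Hc|\leqslant C(|G|+y|\sigma|),\qquad |\Hc_\sigma|\leqslant C(|G|+y),\qquad |\Hc_y|\leqslant C(|G|+|\sigma|).
\end{equation}
So $\Hc=O(\eps)$, and the total derivative of $\Hc$ in $y$ is $O(\eps+\one)$. The total derivative of $\A$ is $O(1+\eps^{-1}\one)$.
From $V^{(1)}=\A^{-1}(\Hc-(\J-2y\A)\partial_yV)$ we deduce
\[
|V^{(1)}|\leqslant C\eps,\qquad \|\partial_yV^{(1)}\|\leqslant C\sqrt\eps .
\]
The pressure behind the shock has a nonzero derivative in $\delta$. Hence \eqref{esh} gives $|\xi^{(1)}|+|\delta^{(1)}|+|\xi^{(2)}|\leqslant C\eps$.
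Differentiating \eqref{ee} in $t$ and using Gronwall's lemma in $y$, we get $|\eta^{(1)}|\leqslant C\sqrt\eps$.
Finally, differentiating \eqref{eV} gives
$|V^{(2)}|\leqslant C(|\partial_yV^{(1)}|+|G^{(1)}|+|\sigma^{(1)}|)$.
\end{proof}

\begin{rem}
Data with a large layer exist. Let $\mathcal S$ be smooth, with values in $I$, constant near $0$ and supported in $[0,1[$. Take $b=0$, $\xi(1)=0$ and $\sigma_L=\mathcal S(Y/\eps)$.
Let $\hat V=(\hat p,\hat\beta)$ be the conical flow near $\theta_c$ which is tangent to the cone, with pressure $p_c$ there and entropy $s^0+\mathcal S(0)$.
By \eqref{TMode}, every such flow has $p'=0$ and $\beta'=-1$ on the cone, so $\hat V-V^0=O(Y^2)$.
Take $\tilde V=\chi(Y/\eps)(\hat V-V^0)$, where the cut-off $\chi$ equals $1$ near $0$.
These data agree with an exact solution near each end of the section, so they are compatible. They satisfy \textup{(D1)--(D3)}.
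\end{rem}

From now on we consider a smooth solution on $[0,T]\times[0,1]$ such that
\begin{equation}\label{boot}
|G|+|G^{(1)}|+|\partial_yV|+|\sigma_S|+|\sigma_S^{(1)}|\leqslant\nu,
\end{equation}
where $\nu$ is a small constant to be chosen. Then $X$ is comparable to $e^t$, and (D1) gives
\begin{equation}\label{dat}
|\dd^{(j)}|\leqslant C\eps\,e^{-\min(\kappa_1,2)t}\qquad(j\leqslant2).
\end{equation}
We introduce
\[
\mathcal D:=\int_0^T\Big(\mathcal E+e^{2\kappa t}\sum_{j\leqslant2}|\delta^{(j)}|^2\Big)dt,\qquad
\mathcal D_L:=\sum_{j\leqslant2}\int_0^T\!\!\int_0^{\ell(t)}e^{2\kappa t}|V^{(j)}|^2\,dy\,dt .
\]

\subsection{Estimates of the entropy}

Put $\mathcal I_j:=\int_0^Te^{2\kappa t}|\sigma^{(j)}(t,1)|^2dt$.

\begin{lem}\label{ent}
Let $j\leqslant2$, and let $\omega\geqslant0$ be a bounded function of $y$. Then
\begin{gather*}
\int_0^T\!\!\int_0^1e^{2\kappa t}\omega\,|\sigma^{(j)}|^2\,dy\,d t\leqslant\mathcal I_j\int_0^1\omega\,y^{-\kappa}dy+C\eps\sup\omega,\\
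e^{2\kappa T}\|\sigma^{(j)}(T)\|^2\leqslant2\mathcal I_j+C\eps .
\end{gather*}
\end{lem}

\begin{proof}
The function $\sigma^{(j)}$ solves \eqref{es}.
Where $ye^{2t}\leqslant1$ it equals $\sigma^{(j)}(0,ye^{2t})$. This region contributes at most $C\eps e^{-2t}$ to $\|\sigma^{(j)}(t)\|^2$, and $\kappa<1$.
Where $ye^{2t}\geqslant1$ it equals $\sigma^{(j)}(t',1)$, with $t':=t+\frac12\log y$.
For the first inequality, use $e^{2\kappa t}=y^{-\kappa}e^{2\kappa t'}$ at fixed $y$.
For the second one, use $dy=2e^{2(t'-T)}dt'$ at $t=T$.
\end{proof}

\subsection{Normal estimates}

The equations give the derivatives in $y$. By \eqref{eV}, \eqref{transp} and \eqref{boot},
\begin{equation}\label{normal}
|\partial_yV|\leqslant C\big(|V^{(1)}|+|G|+y|\sigma|\big),\qquad
|\partial_yV^{(1)}|\leqslant C\big(|V^{(2)}|+|G^{(1)}|+|\sigma^{(1)}|\big).
\end{equation}
Differentiate \eqref{ee} up to twice in $t$. The first derivatives in $t$ of the arguments of $\mathcal K$ are bounded, so Gronwall's lemma in $y$ yields
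\begin{equation}\label{eta}
\sum_{j\leqslant2}\|\eta^{(j)}\|_{L^\infty}\leqslant C\sum_{j\leqslant2}\big(\|V^{(j)}\|+\|\sigma^{(j)}\|+|\xi^{(j)}|+|\dd^{(j)}|\big).
\end{equation}
We also have $|\partial_y\eta|\leqslant C(\nu+\one)$. Recall that $2y\partial_y\sigma=\sigma^{(1)}$. With \eqref{layer}, the total derivatives of $\A$ satisfy
\begin{equation}\label{coef}
\begin{gathered}
|\A-\A^0|+|\partial_t\A|+|y\partial_y(\A-\A^0)|\leqslant C(\nu+\one),\\
|y\partial_y\A|\leqslant C\Big(y+\nu+\frac y\ell\one\Big).
\end{gathered}
\end{equation}

Set $\mathsf Z:=\sum_{j\leqslant2}(|G^{(j)}|+|\sigma^{(j)}|)$.
By \eqref{esh} we have $\mathcal I_j\leqslant C\mathcal D$.
Then Lemma \ref{ent}, \eqref{dat} and \eqref{eta} give the first of the two inequalities
\begin{equation}\label{Z}
\iint e^{2\kappa t}\mathsf Z^2\leqslant C(\mathcal D+\eps),\qquad
\iint_Le^{2\kappa t}\mathsf Z^2\leqslant C\mathcal D_L+C\eps(\mathcal D+1).
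\end{equation}
For the second one, note that $L$ has width $C_0\eps e^{-2t}$, that $\sigma^{(j)}$ is bounded on $L$, and that the components of $G^{(j)}$ other than $V^{(j)}$ are controlled uniformly in $y$.

\subsection{Conormal estimates}

\begin{prop}\label{energy}
There exist $\nu,\eps_0,C>0$, independent of $T$, such that \eqref{boot} and $\eps\leqslant\eps_0$ imply
$\mathcal E(T)+\mathcal D\leqslant C\eps$.
\end{prop}

\begin{proof}
The proof has four steps.

\smallskip\noindent\textbf{Step 1} (Commutators).
The derivative $\partial_t$ commutes with $\partial_t-2y\partial_y$. For $j\leqslant2$ we claim that
\begin{equation}\label{comm}
\Lb V^{(j)}=\Hc^0_VV^{(j)}+\Hc^0_\sigma\sigma^{(j)}+F_j,\qquad
|F_j|\leqslant C(\nu+\one)\mathsf Z+C|\dd^{(j)}| .
\end{equation}
Indeed, by \eqref{H1} the linear part of $\Hc$ involves only $V$, $\sigma$ and $\dd$.
The rest of $\Hc$ vanishes to second order at $(\sigma,G)=0$, and both $(\sigma,G)$ and its first derivative in $t$ are $O(\nu+\one)$.
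The commutator consists of terms of the form
\[
\partial_t\A\,(\partial_t-2y\partial_y)V^{(i)}\quad(i\leqslant1)\qquad\text{and}\qquad\partial_t^2\A\,(\partial_t-2y\partial_y)V .
\]
The first ones are bounded by \eqref{normal} and \eqref{coef}.
In the last one, $|\partial_t^2\A|\leqslant C\mathsf Z$ and the other factor is $O(\nu)$.

\smallskip\noindent\textbf{Step 2} (A multiplier adapted to the layer).
Let $K\geqslant1$. Define the Lipschitz function
\[
\varphi(t,y):=Ky\,e^{Ky/\ell}\quad\text{if } y\leqslant\ell,\qquad
\varphi(t,y):=K\ell\,e^K\,\frac{1-y}{1-\ell}\quad\text{if } y\geqslant\ell .
\]
It vanishes at $y=0$ and at $y=1$, and $\varphi+|\partial_t\varphi|+y|\partial_y\varphi|\leqslant C_K\eps$.
Below, $\eps$ is so small that $C_K\eps\leqslant1$, and the constants $C$, $c_0$ do not depend on $K$. Set
\[
\Nb:=a_0\,\mathrm{Id}+(a_1-\varphi)\J\A,\qquad \Pb:=\A\Nb,\qquad
\Fb:=a_0\J+(a_1-\varphi)\A-2y\Pb .
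\]
The matrices $\Pb$ and $\Fb=(\J-2y\A)\Nb$ are symmetric.
The matrix $\Pb$ is uniformly positive: it is close to $\Pb^0$ outside $L$, and close to $a_0(0)\A$ on $L$.
The identity \eqref{id} holds for $\Lb$, $\Nb$, $\Pb$, $\Fb$, with $\mathcal B^0$ replaced by
\[
\mathcal B:=-\tfrac12V\cdot(2\kappa\Pb+\partial_t\Pb+\partial_y\Fb)V-\Nb V\cdot(\Hc^0_VV+\Hc^0_\sigma\sigma).
\]
The form $\mathcal B^0$ is given by the same formula with the unperturbed matrices.
Since $|a_1|\leqslant Cy$, every occurrence of $\partial_y\A$ carries a factor $O(y)$, except in the term $\partial_y(\varphi\A)$. Hence \eqref{coef} gives
\[
\big|\mathcal B-\mathcal B^0-\tfrac12V\cdot\partial_y(\varphi\A)V\big|\leqslant(C\nu+C\one+C_K\eps)(|V|^2+\sigma^2).
\]
On $L$ we have $\partial_y\varphi=(\varphi/y)(1+Ky/\ell)$ and $\varphi/y\geqslant K$. For $K$ large and $\nu$ small, \eqref{coef} shows that
\[
\partial_y(\varphi\A)\geqslant\frac\varphi y\Big(c_0\Big(1+\frac{Ky}\ell\Big)-C\Big(\nu+\frac y\ell\Big)\Big)\mathrm{Id}\geqslant\frac{c_0K}2\,\mathrm{Id}\qquad\text{on }L.
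\]
Outside $L$ we have $|\partial_y(\varphi\A)|\leqslant C_K(\nu+\eps)$. With Proposition \ref{mult}$(c)$, we conclude that
\begin{equation}\label{bulk}
\mathcal B\geqslant c_0(1+K\one)|V|^2-\mu\sigma^2-\big(C\one+C_K(\nu+\eps)\big)(|V|^2+\sigma^2).
\end{equation}

\smallskip\noindent\textbf{Step 3} (Boundary terms).
At $y=0$ we have $\Fb=a_0\J$ and $V_\beta^{(j)}=0$, so the flux vanishes.
At $y=1$ we have $\Fb=\Fb^0+O(\nu)$.
Put $\mathsf z:=\sum_{i\leqslant2}(|\delta^{(i)}|+|\xi^{(i)}|+|\dd^{(i)}|)$.
Differentiating \eqref{esh}, we find at $y=1$
\[
(V^{(j)},\sigma^{(j)})=d\mathcal R(0)(\delta^{(j)},\xi^{(j)})+O(\nu\mathsf z),\qquad
\partial_t\xi^{(j)}=\delta^{(j)}-\xi^{(j)}+O(\nu\mathsf z).
\]
By Proposition \ref{mult}$(b)$,
\begin{multline}\label{bord}
\tfrac12e^{2\kappa t}\,V^{(j)}\cdot\Fb V^{(j)}\big|_{y=1}\geqslant\frac{c_2}2\frac d{dt}\big(e^{2\kappa t}|\xi^{(j)}|^2\big)\\
+e^{2\kappa t}\big(c_1|\delta^{(j)}|^2+(1-\kappa)c_2|\xi^{(j)}|^2-C\nu\mathsf z^2\big),
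\end{multline}
and $|\sigma^{(j)}(t,1)|^2\leqslant\alpha_3^2|\delta^{(j)}|^2+C\nu\mathsf z^2$.
Lemma \ref{ent} with $\omega=\mu$ then gives
\begin{equation}\label{feed}
\iint e^{2\kappa t}\mu\,|\sigma^{(j)}|^2\leqslant c_1'\int_0^Te^{2\kappa t}|\delta^{(j)}|^2dt+C\nu\mathcal D+C\eps,
\end{equation}
where $c_1':=\alpha_3^2\int_0^1\mu y^{-\kappa}dy$. By Proposition \ref{mult}$(c)$, $c_1'<c_1$.

\smallskip\noindent\textbf{Step 4} (Conclusion).
Multiply \eqref{comm} by $e^{2\kappa t}\Nb V^{(j)}$, integrate over $[0,T]\times[0,1]$, and sum over $j\leqslant2$.
The term \eqref{feed} is absorbed by \eqref{bord}.
The errors in \eqref{comm} and \eqref{bulk} are bounded by \eqref{dat} and \eqref{Z}, and the initial terms by Lemma \ref{init}. We obtain
\[
c_0\big(\mathcal E(T)+\mathcal D+K\mathcal D_L\big)\leqslant C\mathcal D_L+C_K(\nu+\eps)(\mathcal D+\eps)+C\eps+C\eps\sqrt{\mathcal D}.
\]
We choose $K$ large, then $\nu$ small, and then $\eps_0$ small.
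\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Lemma \ref{init} and \eqref{layer}, the inequality \eqref{boot} is strict at $t=0$ when $\eps$ is small.
As long as it holds, Proposition \ref{energy} and Lemma \ref{ent} give
\[
\sum_{j\leqslant2}\big(\|V^{(j)}\|+\|\sigma^{(j)}\|+|\xi^{(j)}|\big)\leqslant C\sqrt\eps\,e^{-\kappa t}.
\]
The same bound follows successively for the following quantities:
\begin{enumerate}[$\bullet$]
\item $\delta$ and $\delta^{(1)}$, by the last equation of \eqref{esh};
\item $\eta$ and $\eta^{(1)}$ in $L^\infty$, by \eqref{eta};
\item $V$ and $V^{(1)}$ in $H^1(0,1)$, by \eqref{normal}, and hence in $L^\infty$;
\item $\sigma$ and $\sigma^{(1)}$ at $y=1$, by \eqref{esh}.
\end{enumerate}
Transporting the last bound by \eqref{es}, and using \eqref{layer}, we get
\begin{equation}\label{sS}
|\sigma_S|+|\sigma_S^{(1)}|\leqslant C\sqrt\eps\,(1+ye^{2t})^{-\kappa/2}.
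\end{equation}
In particular $y|\sigma|\leqslant C\sqrt\eps\,e^{-\kappa t}$, since $y|\sigma_L|\leqslant C\ell$.
The first inequality of \eqref{normal} now gives
\begin{equation}\label{fin}
|G|+|G^{(1)}|+|\partial_yV|\leqslant C\sqrt\eps\,e^{-\kappa t}.
\end{equation}

For $\eps$ small, \eqref{sS} and \eqref{fin} improve \eqref{boot}. By continuity they hold on the whole interval of existence.
The assumptions of the local theory then hold uniformly.
For fixed $\eps$ the function $ds/d\psi$ is bounded, so $(p,\beta,s)$ is bounded in $C^1$ when $X$ is bounded.
Therefore $X_*=\infty$.

Statement $(i)$ follows from \eqref{fin} and \eqref{chain}.
Statement $(ii)$ is \eqref{sS}, because $\psi=\Psi(1)ye^{2t}$.
Finally, at fixed $X$,
\[
X(Y-b)=\int_0^\psi\frac{X\,d\psi'}{R\rho u_1}.
\]
For bounded $\psi'$ and $X\to\infty$, we have $R/X\to\sin\theta_c$, $p\to p_c$ and $\beta\to0$ uniformly. This proves $(iii)$. \qed

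\subsection{Proof of Theorem \ref{pot}}

A potential flow solves \eqref{sym} with constant entropy.
On the shock, the mass flux and the tangential velocity are continuous.
Since $N_s>0$, these two relations and the Bernoulli law determine the state behind the shock as a smooth function of $\delta$.
They also give the first two identities of \eqref{RH}, with $0<k<1$.
Thus Lemma \ref{mono} and Proposition \ref{reduction} hold, with $\sigma\equiv0$.

In the proof of Proposition \ref{mult}, we now have $U=\dot u$, and \eqref{bc} holds with $\alpha_1=(1-k)v_-$ and $\alpha_2=1$.
Step 5 is not needed, so the proposition holds for every $\kappa\in\,]0,1[$ with $\mu=0$.
By \eqref{alg}, $V_p=-\rho(wU_r+vm)/N$, so the pressure behind the shock still has a nonzero derivative in $\delta$.
The rest of section \ref{stab} applies without change. \qed

\noindent 2020 MSC: 35L67, 35L50, 35Q31, 35R35, 76J20, 76L05, 76N20.

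\end{document}
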